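# Fukaya's conjecture on collapsing Hermitian–Yang–Mills connections, in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hermitian–Yang–Mills connections of any rank on Kähler $n$-folds that collapse along Lagrangian tori to a semi-flat Calabi–Yau limit. Assuming only the natural energy bound, we prove that a subsequence converges to flat connections on all fibres outside a closed rectifiable set of codimension two. These flat connections form a harmonic Lagrangian multisection of the mirror. The curvature stays bounded on every fibre outside a set of Hausdorff codimension at least two. A local example shows that this last set need not be closed or rectifiable.

## 1. Introduction

Fukaya [Fk, Conjecture 5.5] proposed a gauge-theoretic counterpart of the SYZ conjecture. We use the formulation recorded in [DJ, DJZ]. Take Yang–Mills connections on Calabi–Yau manifolds whose torus fibres collapse. Then, away from a rectifiable set of codimension at least two in the base, the curvature should be bounded and the restrictions to the fibres should converge to flat connections. These should define a special Lagrangian cycle in the mirror.

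To my knowledge, the previous results concern rank one or complex dimension two.

* Chen [Ch] treated line bundles on semi-flat manifolds.
* Nishinou [Ni] treated rank two on two-dimensional complex tori. Fu and Fu–Zhang [Fu] analysed an explicit rank two family.
* Datar–Jacob [DJ] treated a fixed holomorphic bundle on an elliptic K3 surface.
* Datar–Jacob–Zhang [DJZ] have the strongest result. They proved a version of the conjecture for projective elliptic K3 surfaces with a section and singular fibres of types $I_1$ and $II$, under non-degeneracy assumptions on the spectral covers.

We treat every dimension and rank, with no non-degeneracy assumption.

### Setting

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open, and let $\Gamma\subset\mathbb R^n$ be a lattice. Let $g=\operatorname{Hess}\mathcal K$ be smooth and positive definite, with constant determinant. In the complex coordinates $x+iy$, the semi-flat Calabi–Yau structure on $\Omega\times\mathbb R^n$ is
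$$G_\infty=g_{il}(dx^idx^l+dy^idy^l),\qquad \omega_\infty=g_{il}\,dx^i\wedge dy^l.$$
Let $\varepsilon_k\to0$ and $X_k=\Omega\times(\mathbb R^n/\varepsilon_k\Gamma)$. Write $\pi$ for the projection to $\Omega$ and $T_x$ for its fibres. We assume:

**(H1)** $X_k$ has a Kähler structure $(G_k,J_k,\omega_k)$ whose lift to $\Omega\times\mathbb R^n$ converges in $C^\infty_{\rm loc}$ to the semi-flat one. The class $[\omega_k]$ vanishes on the fibres.

**(H2)** $A_k$ is a unitary connection of rank $Q$ on $X_k$ with $F_k^{0,2}=0$ and $i\Lambda_{\omega_k}F_k=\varepsilon_k^{-1}\lambda_k\operatorname{Id}$, where $\lambda_k\in\mathbb R$. For each compact $K\subset\Omega$, the energy $\varepsilon_k^{2-n}\int_{\pi^{-1}K}|F_k|^2$ is bounded.

Put
$$e_k(x)=\varepsilon_k^2\operatorname{avg}_{T_x}|F_k|^2,\qquad f_k(x)=\varepsilon_k\sup_{T_x}|F_k|.$$

Hypothesis (H1) describes the generic region of a polarised maximal degeneration, with $[\omega_k]=\varepsilon_kc_1(L)$; see Li [Li] and Blum–Liu [BL]. There the energy bound follows from Chern–Weil theory when the topological type of the bundle is fixed. Moreover, $f_k$ is the size of the curvature in the Calabi–Yau metric of class $c_1(L)$. After a hyperkähler rotation, (H1) also holds near the smooth fibres of collapsing elliptic K3 surfaces [GTZ].

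Let $T^\vee=\mathbb R^n/2\pi\Gamma^*$. A point $v\in T^\vee$ gives the flat connection $d-iv\cdot dy$ on $\mathbb R^n/\Gamma$. Thus $\operatorname{Sym}^QT^\vee$ parametrises flat unitary connections of rank $Q$. The mirror is $\Omega\times T^\vee$, with symplectic form $dx^l\wedge dv_l$.

**Theorem A.** Assume (H1) and (H2). After passing to a subsequence, $\lambda_k\to\lambda$, and there are

* a closed $(n-2)$-rectifiable set $S\subset\Omega$ of locally finite $\mathcal H^{n-2}$ measure, and
* a map $u=\sum_a[u_a]:\Omega\setminus S\to\operatorname{Sym}^QT^\vee$, locally of class $C^\alpha\cap W^{1,2}$ with $\alpha=\alpha(n,Q)>0$,

such that the following hold.

1. On compact subsets of $\Omega\setminus S$ we have $\varepsilon_kf_k\le C\varepsilon_k^\alpha$. If $x_k\to x\notin S$, then $A_k|_{T_{x_k}}$, rescaled to $\mathbb R^n/\Gamma$, converges in $C^0$ modulo gauge to the flat connection $u(x)$.
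2. Outside a relatively closed set $Z\subset\Omega\setminus S$ of Hausdorff dimension at most $n-2$, the map $u$ is locally a sum of smooth sheets, any two equal or disjoint. Each sheet $v$ satisfies
$$\partial_iv_l=\partial_lv_i,\qquad g^{il}\partial_iv_l=\lambda.\tag{1.1}$$
3. As measures on $\Omega\setminus S$, we have $e_k\rightharpoonup\sum_a|Du_a|_g^2$.
4. There is a set $N\subset\Omega$ of Hausdorff dimension at most $n-2$ such that $\sup_kf_k(x)<\infty$ for every $x\notin N$. The bound is locally uniform on the open subset of $\Omega\setminus S$ where $u$ has $Q$ distinct values.

The first equation in (1.1) says that the sheets are Lagrangian. The second is the linearised special Lagrangian equation, which is the mirror of the Hermitian–Yang–Mills equation [LYZ]. For $n=2$ and $\lambda=0$ it is exactly the special Lagrangian equation.

**Proposition B.** There is a sequence satisfying (H1) and (H2), with $n=Q=2$ and flat metrics, such that along every subsequence $f_k(x)$ is unbounded for all $x$ in a dense $G_\delta$ set.

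So over the semi-flat region the conjecture holds with one amendment: the exceptional set for the curvature bound is controlled only in dimension. Under the local hypotheses (H1) and (H2), this amendment is necessary. I do not know whether it can be avoided on compact manifolds. Nothing is claimed over the singular locus of the fibration, or about the components of $A_k$ along the base, which [DJZ] also control in their setting.

### Method

In rank at least two every flat connection on a torus is reducible, so the usual adiabatic elliptic estimates fail. We use an idea of Xu [X], who lacked elliptic estimates near an approximate Lagrangian boundary condition for instantons. He writes the energy as a Chern–Simons action and bounds this action by an isoperimetric inequality. This yields power decay of the energy and then a diameter estimate.

Xu's inequality needs a non-degenerate moduli space. Section 4 proves one that holds at reducible connections, with an error depending on $\varepsilon$. Section 5 combines it with Almgren's theory to obtain the decay and diameter estimates in every dimension. Section 7 obtains the curvature bound by induction on the rank.

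## 2. Multivalued functions

Let $\mathcal A_Q$ be the space of unordered $Q$-tuples in $\mathbb R^n$, with the optimal matching metric $\mathcal G$. A map $w=\sum[w_a]\in W^{1,2}(B,\mathcal A_Q)$ on a ball $B\subset\mathbb R^n$ is approximately differentiable a.e. and obeys the chain rule. Also $Dw_a=Dw_b$ a.e. on $\{w_a=w_b\}$. Put $\operatorname{Dir}(w)=\int\sum|Dw_a|^2$.

Call a point *regular* if near it $w$ is a sum of smooth sheets, any two equal or disjoint. We use the following published results.

* **(F1)** (Almgren; see [DS1].) $\mathcal A_Q$ is bi-Lipschitz to a Lipschitz retract of a Euclidean space.
* **(F2)** (Almgren; see [DS1].) A Dir-minimiser has interior $C^{\alpha_0}$ seminorm at most $C\operatorname{Dir}(w)^{1/2}$, where $\alpha_0=\alpha_0(n,Q)\in(0,1]$. Its non-regular set has dimension at most $n-2$.
* **(F3)** (Stuvard [St].) The same dimension bound holds for $Q$-valued normal fields that minimise the Jacobi functional on a Lipschitz domain of a compact oriented minimal $n$-submanifold of a closed manifold.
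* **(F4)** (Concentration compactness [DS3].) Suppose $\operatorname{Dir}(w_k)\le C$. Along a subsequence there are $\zeta^s\in W^{1,2}(B,\mathcal A_{Q_s})$ with $\sum Q_s=Q$ and $\sum\operatorname{Dir}(\zeta^s)\le C$, and vectors $c_k^s$ with $|c_k^s-c_k^{s'}|\to\infty$ for $s\ne s'$, such that
$$\mathcal G\Big(w_k,\ \sum_s\sum_a[\zeta^s_a+c_k^s]\Big)\to0\quad\text{in }L^2.\tag{2.1}$$
* **(F5)** ([DS2].) The graph of a Lipschitz $Q$-valued map is a current without boundary over the interior of its domain.

Let $\Xi$ be an $(n-1)$-form on $B\times\mathbb R^n$ that is a sum of terms $\chi(x)v_i\,dv_l\wedge dx^I$ and $\chi(x)v_iv_l\,dx^J$, with $\chi\in C_c^\infty(B)$. Then
$$\int_B\sum_aw_a^*d\Xi=0\qquad\text{for all }w\in W^{1,2}(B,\mathcal A_Q).\tag{2.2}$$
For Lipschitz $w$ this is (F5). In general, (F1) and Lipschitz truncation give maps of Lipschitz norm $O(L)$ that agree with $w$ outside a set of measure $o(L^{-2})$. The integrand is $O(|w|^2+|Dw|^2)$, so we may let $L\to\infty$.

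The next lemma is a calibration argument, as in Spadaro's treatment of complex varieties [Sp].

**Lemma 2.1.** Suppose the sheets of $w\in W^{1,2}(B,\mathcal A_Q)$ satisfy (1.1) a.e., with $\lambda=0$. Then the non-regular set of $w$ has dimension at most $n-2$. If $g$ is Euclidean, then $w$ minimises Dir on every smaller ball.

*Proof.* Regard the sheets as 1-forms on $(B,g)$. Since $\det g$ is constant, $g^{il}\Gamma_{il}^j=0$. So (1.1) says that $dv=0$ and $\operatorname{div}v=0$. For any 1-form $v$, Bochner's identity gives
$$|\nabla v|^2+\operatorname{Ric}(v,v)=|dv|^2+(\operatorname{div}v)^2-\operatorname{div}\big((\operatorname{div}v)v-\nabla_vv\big).$$
The last term is $v^*d\Xi$ for a form $\Xi$ of the above type, apart from compact support.

Take a competitor on a smaller ball and extend it by $w$. Multiply $\Xi$ by a cutoff equal to one on that ball. By (2.2), the last term has the same integral over that ball for $w$ and for the competitor. Hence $w$ minimises $\int\sum_a\big(|\nabla w_a|^2+\operatorname{Ric}(w_a,w_a)\big)$.

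To apply (F3), extend $g$ from the smaller ball to a sphere. Near the zero section of its cotangent bundle, use the metric $(1+\operatorname{Ric}(v,v)/n)g\oplus g$ in the Levi-Civita splitting. Extend this metric to the double of a disc bundle. The zero section is fixed by $v\mapsto-v$, so it is totally geodesic. Its Jacobi functional is the one just minimised. ∎

## 3. Local estimates

Write $F^+$ for the component of $F$ orthogonal to the primitive $(1,1)$-forms. The induction in Section 7 requires approximate solutions, so we allow $F^+\neq0$.

A **configuration of order $m\ge2$** consists of:

* a Kähler structure $(G,J,\omega)$ on $B_1\times(\mathbb R^n/\varepsilon\Gamma)$ that is $\delta$-close in $C^{m+4}$ to the standard one, with $[\omega]=0$ on the fibres;
* a unitary connection $A$ of rank $Q$ with $|\nabla^qF^+|\le1$ for $q\le m$.

Until Section 7 we take $m=2$. The number $\delta$ is small, and constants depend only on $n,Q,\Gamma,m$. Matrices carry the Hilbert–Schmidt norm. Define $e$ and $f$ as before, and set
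$$\Theta(x,r)=r^{2-n}\int_{B_r(x)}e,\qquad\sigma(x,r)^2=\Theta(x,r)+(\varepsilon/r)^2.$$
We call $\sigma=\sigma(0,1)$ the **size** of the configuration. Restricting to $B_r(x)$ and dilating by $1/r$ gives a configuration of size $\sigma(x,r)$. Under this operation $\varepsilon$ becomes $\varepsilon/r$ and $f$ becomes $rf$.

On a Kähler manifold, $*F+F\wedge\omega^{n-2}/(n-2)!$ is a parallel linear function of $F^+$. By the Bianchi identity, $d_A^*F$ is therefore bounded in $C^{m-1}$. We also get
$$|F|^2\,d{\rm vol}=\operatorname{tr}(F\wedge F)\wedge\frac{\omega^{n-2}}{(n-2)!}+O(|F^+|^2)\,d{\rm vol}.\tag{3.1}$$

### Monotonicity and pointwise bounds

**Lemma 3.1.** Fix $x_0$. Let $\rho(x)$ be the length of $x-x_0$ in the norm dual to $G^{-1}(dx^i,dx^l)(x_0,0)$. Then
$$e^{Cr}\Big((\varepsilon r)^{2-n}\int_{\{\rho<r\}}|F|^2\,d{\rm vol}+\varepsilon^2\Big)$$
is nondecreasing for $r\ge\varepsilon$, as long as $\{\rho<r\}$ lies over $B_1$. In particular,
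$$\Theta(x,s)\le C(\Theta(x,r)+\varepsilon^2)\qquad(\varepsilon\le s\le r,\ B_r(x)\subset B_1).$$

*Proof.* Let $\mathsf P(v,w)=\langle\iota_vF,\iota_wF\rangle$ and $\mathsf T=\frac12|F|^2G-\mathsf P$. Then $\operatorname{div}\mathsf T=O(|F|)$. The form $\mathsf P$ is nonnegative, has trace $2|F|^2$, and is $J$-invariant up to $O(|F|)$.

Let $H$ be the orthogonal complement of the vertical distribution $V$. The restriction $\omega|_V$ has zero periods and bounded derivative, so it is $O(\varepsilon)$. Hence $JV$ is $O(\varepsilon)$-close to $H$, and
$$\operatorname{tr}_H\mathsf T=(n/2-1)|F|^2+O(\varepsilon|F|^2+|F|).$$
Let $X$ be the lift to $H$ of the vector field $x-x_0$. Over $\{\rho<r\}$ we have
$$\nabla X=\operatorname{pr}_H+O(r),\qquad X\rho=\rho,\qquad\rho\nabla\rho=X+O(r\rho).$$

Take a nonincreasing cutoff $\chi$ supported in $[0,1]$, and put $I(r)=\int\chi(\rho/r)|F|^2$. Pair $\operatorname{div}\mathsf T$ with $\chi(\rho/r)X$ and use $\mathsf P\ge0$. This gives
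$$(n-2)I\le rI'+Cr(I+rI')+C\int\chi|F|.$$
The last integral is at most $rI+Cr^{n-1}\varepsilon^n$. Thus $(r^{2-n}I)'\ge-Cr^{2-n}I-C\varepsilon^n$. Now let $\chi$ tend to the indicator function of $[0,1)$. ∎

**Lemma 3.2.** If $\sigma$ is small, then
$$\int_{B_{7/8}}f^2\le C\sigma^2,\qquad\sup_{B_{7/8}}\varepsilon f\le C\sigma^2.$$

*Proof.* We follow the Uhlenbeck–Nakajima argument [Na] on the universal cover. Let $w=|F|^2+1$, and let $\mathbb B_s$ denote $2n$-dimensional balls. The Bochner formula gives $\Delta w\ge-Cw^{3/2}$. Price's radial variation [Pr] shows that $e^{Cs}s^{4-2n}\int_{\mathbb B_s}w$ is nondecreasing, since $\operatorname{div}\mathsf T=O(w)$.

Suppose $E=s^{4-2n}\int_{\mathbb B_s(p)}w$ is small. Let $q$ maximise $(s/2-|q-p|)^4w(q)$ on $\mathbb B_{s/2}(p)$, and put $2r_0=s/2-|q-p|$. Then $w\le16w(q)$ on $\mathbb B_{r_0}(q)$. At the radius $r=\min(r_0,w(q)^{-1/4})$, the mean value inequality and monotonicity give $r^4w(q)\le CE<1$. Therefore $r=r_0$ and $s^4w(p)\le CE$.

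For $p$ over $x\in B_{7/8}$ and $\varepsilon\le s\le1/16$, Lemma 3.1 gives $E\le C(s\sigma/\varepsilon)^2$. So for a small constant $c$ and all $\varepsilon\le s\le c\varepsilon/\sigma$,
$$f(x)^2\le C\big(\operatorname{avg}_{B_s(x)}e+\varepsilon^2\big).$$
The choice $s=\varepsilon$ gives the first claim. The choice $s=c\varepsilon/\sigma$ gives the second. ∎

From now on all sizes are small enough for Lemma 3.2.

### Holonomy

Fix a basis $\gamma_1,\dots,\gamma_n$ of $\Gamma$ and write $y=\varepsilon\sum\theta^j\gamma_j$. Let $U_j(p)$ be the holonomy of the $\theta^j$-circle through $p$. Let $h(p)\in U(Q)^n/U(Q)$ be the conjugacy class of $(U_1,\dots,U_n)$. Put $\mathcal F=i\varepsilon F$ and $\langle W\rangle=\operatorname{avg}_{T_x}\operatorname{tr}W$.

If $\mathcal P_t$ is parallel transport along the circle, then
$$\nabla_vU_j=iU_j\int_0^1\mathcal P_t^{-1}\mathcal F(v,\gamma_j)\mathcal P_t\,dt.\tag{3.2}$$
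Hence $|\nabla U_j|\le Cf$ and $|[U_j,U_{j'}]|\le C\varepsilon f$.

The **branch condition** holds over a set if, for each $j$, some fixed point of the unit circle stays at distance at least $1/Q$ from the spectrum of $U_j$ over that set. It holds whenever $h$ has diameter at most $1/Q$ there.

Under this condition $U_j=e^{i\varphi_j}$, where $\varphi_j$ is Hermitian with spectrum in a fixed subinterval of $[0,4\pi]$ of length $2\pi-2/Q$. Define the derivation $\mathcal D_j=\nabla_{\partial/\partial\theta^j}+i[\varphi_j,\cdot\,]$. Then
$$|\nabla\varphi_j|\le Cf,\qquad|[\varphi_j,\varphi_{j'}]|+|\mathcal D_j\varphi_{j'}|\le C\varepsilon f.\tag{3.3}$$
Define the Hermitian tuple $\Phi=(\Phi_1,\dots,\Phi_n)$ by $\gamma_j\cdot\Phi=\varphi_j$.

**Lemma 3.3.** Over a ball in $B_{7/8}$ with the branch condition, there is an $\mathcal A_Q$-valued map $u_A$ with $|Du_A|\le Cf$ and the following property. For every $p\in T_x$, the tuple $\Phi(p)$ is within $C(\varepsilon f(x))^{1/2}$ of a commuting tuple with joint spectrum $u_A(x)$.

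*Proof.* First, a Hermitian tuple with commutators of norm at most $\kappa$ is within $C\sqrt\kappa$ of a commuting tuple. We prove this known estimate by induction on $Q$. By homogeneity, assume the tuple is trace-free and has norm one. Then some entry has a spectral gap of size at least $c$. In the corresponding splitting, the off-diagonal blocks of all entries are $O(\kappa)$. Delete them. The diagonal blocks have commutators $O(\kappa)$, so the induction applies.

Next, commuting tuples modulo conjugation form an isometric copy of $\mathcal A_Q$. This is the Hoffman–Wielandt argument: the squared distance between two diagonal tuples, one conjugated by a unitary matrix $W$, is $\sum|W_{ab}|^2|v_a-v'_b|^2$. By Birkhoff's theorem this is minimised at a permutation.

By (F1) and Lipschitz extension, there is a Lipschitz retraction from all Hermitian tuples modulo conjugation onto $\mathcal A_Q$. Let $u_A(x)$ be the image of $\Phi(x,0)$, and use (3.3). ∎

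## 4. The isoperimetric inequality

Assume the branch condition. Fix $j$, and write $\theta=\theta^j$ and $\varphi=\varphi_j$. The connection $A+i\varphi\,d\theta$ has trivial holonomy on the $\theta$-circles. In a frame that is parallel for it along these circles,
$$A=\mathfrak a-i\varphi\,d\theta,\qquad\partial_\theta\varphi=0,\qquad\partial_\theta=\mathcal D_j.$$
Here $\mathfrak a$ is a 1-form in the other variables. Such frames exist locally in those variables and differ by $\theta$-independent gauge transformations. Therefore $\dot{\mathfrak a}=\partial_\theta\mathfrak a$ and $\tilde{\mathfrak a}=\mathfrak a-\int_0^1\mathfrak a\,d\theta$ are globally defined.

Let $R$ be the curvature of $\mathfrak a$. Then
$$F=R+d\theta\wedge(\dot{\mathfrak a}+i\nabla\varphi).\tag{4.1}$$
It follows that $|\dot{\mathfrak a}|+|\tilde{\mathfrak a}|\le Cf$. For a base vector $v$, it also follows that $\nabla_v\varphi_j-\mathcal F(v,\gamma_j)=i\partial_\theta\tilde{\mathfrak a}(v)$. Integrating by parts in $\theta$, we get for every endomorphism field $W$
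$$\big|\langle W\nabla_v\varphi_j\rangle-\langle W\mathcal F(v,\gamma_j)\rangle\big|\le C|v|\,f\sup_{T_x}|\mathcal D_jW|.\tag{4.2}$$

For $j'\ne j$, define a 2-form on the base by
$$\kappa^{jj'}(v,w)=\operatorname{avg}_{T_x}\operatorname{tr}(F\wedge F)(\varepsilon\gamma_j,v,w,\varepsilon\gamma_{j'}).$$
By (4.1), the $d\theta$-component of $\operatorname{tr}(F\wedge F)$ is
$$2\operatorname{tr}(\dot{\mathfrak a}\wedge R)+2i\,d\operatorname{tr}(\varphi R)=\partial_\theta\operatorname{CS}(\mathfrak a)+d\big(\operatorname{tr}(\mathfrak a\wedge\dot{\mathfrak a})+2i\operatorname{tr}(\varphi R)\big),$$
where $\operatorname{CS}$ is the Chern–Simons form. Integration in $\theta$ removes the first term and lets us replace $\mathfrak a$ by $\tilde{\mathfrak a}$ in the second. Averaging over the fibre gives
$$\kappa^{jj'}=db^{jj'},\qquad b^{jj'}(v)=2\langle\varphi_j\mathcal F(v,\gamma_{j'})\rangle+O(\varepsilon f^2|v|).\tag{4.3}$$
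The integral of $b^{jj'}$ over a loop is our local action.

**Proposition 4.1 (isoperimetric inequality).** Let $\mathcal L$ be a piecewise smooth loop in the base, and let $d>0$. Suppose that over $\mathcal L$ the spectrum of $\varphi_j$ stays within $d$ of a fixed set of at most $Q$ real numbers. Then
$$\Big|\oint_{\mathcal L}b^{jj'}\Big|\le Cd\oint_{\mathcal L}f+C\varepsilon\Big(1+\frac1d\Big)\oint_{\mathcal L}f^2.$$

*Proof.* For $d\ge1$ this is immediate from (4.3), so let $d<1$. Take the open $2d$-neighbourhood of the given set. Let $t_0<t_1<\cdots$ be the midpoints of those components that meet the spectrum. Put $\Delta_s=t_s-t_{s-1}$, so that $d\le\Delta_s\le C$.

Let $\Pi_s$ be the spectral projection of $\varphi_j$ for the components numbered $s$ and higher. Then
$$\varphi_j=t_0+\sum_{s\ge1}\Delta_s\Pi_s+O(d).$$
The spectral gap defining $\Pi_s$ is at least $\max(2d,\Delta_s-4Qd)\ge\Delta_s/(2Q+1)$. By (3.3),
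$$|\nabla\Pi_s|\le Cf/\Delta_s,\qquad|[\Pi_s,\varphi_{j'}]|+|\mathcal D_{j'}\Pi_s|\le C\varepsilon f/\Delta_s.$$
Let $v$ be the unit tangent of $\mathcal L$. By (4.2),
$$\langle\Pi_s\mathcal F(v,\gamma_{j'})\rangle=\partial_v\langle\Pi_s\varphi_{j'}\rangle-\langle(\nabla_v\Pi_s)\varphi_{j'}\rangle+O(\varepsilon f^2/\Delta_s).$$

The first term on the right integrates to zero. The derivative $\nabla_v\Pi_s$ is off-diagonal with respect to $\Pi_s$. So the second term is bounded by $C\sup|\nabla\Pi_s|\,|[\Pi_s,\varphi_{j'}]|\le C\varepsilon f^2/\Delta_s^2$. Hence $\Delta_s\Pi_s$ contributes at most $C\varepsilon d^{-1}\oint f^2$ to the action.

The scalar $t_0$ contributes zero, by (4.2) with $W=1$. The $O(d)$ remainder contributes at most $Cd\oint f$. ∎

**Corollary 4.2.** Assume the branch condition on $B_{1/2}$. Let $V_1,\dots,V_n$ be nonempty sets of at most $Q$ reals each. Let $D(x)$ be the largest distance from an eigenvalue of $\varphi_j(p)$ to $V_j$, over all $j$ and all $p\in T_x$. Put $\rho_0=1/(4\sqrt n)$. Then for $0<\vartheta<1$,
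$$\Theta(0,\rho_0)\le C(\varepsilon+\vartheta)\sigma^2+C\vartheta^{-3}\Big(\varepsilon^2+\int_{B_{1/2}}D^2\Big).$$

*Proof.* In (3.1), replace $\omega$ by the standard form and absorb the error $C\delta|F|^2$. This bounds $e$ by $C\varepsilon^2$ plus a fixed linear combination of the components of the forms $\kappa^{jj'}$.

Integrate over the cube $[-\rho,\rho]^n$, where $\rho_0<\rho<2\rho_0$. Slice the cube into coordinate squares. By Stokes' theorem, each term becomes an integral of actions of square loops $\mathcal L$ in the boundary of the cube.

Since $|\nabla D|\le Cf$, we have
$$\sup_{\mathcal L}D^2\le C\oint(D^2+Df)\le\vartheta^2\oint f^2+C\vartheta^{-2}\oint D^2.$$
Apply Proposition 4.1 with $d=\sup_{\mathcal L}D+\varepsilon/\vartheta$, and use $d\oint f\le\vartheta\oint f^2+Cd^2/\vartheta$. This gives
$$\Big|\oint b^{jj'}\Big|\le C(\varepsilon+\vartheta)\oint f^2+C\vartheta^{-3}\Big(\varepsilon^2+\oint D^2\Big).$$
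Integrate over the slices, average over $\rho$, and apply Lemma 3.2. ∎

## 5. Energy decay and the diameter estimate

We first identify limits. Write $\mathcal F_{il}=\mathcal F(\partial_{x^i},\partial_{y^l})$.

**Lemma 5.1.** Let $A_k$ be configurations with the branch condition on $B=B_{3/4}$. Suppose their Kähler structures converge uniformly to a semi-flat structure with base metric $g$. Let $\nu_k\ge\sigma_k$ be bounded, with $\varepsilon_k/\nu_k\to0$. Suppose $w_k=u_{A_k}/\nu_k$ has a decomposition as in (F4). Then the sheets of each $\zeta^s$ satisfy (1.1) a.e., with $\lambda=0$.

*Proof.* Fix $s$, and write $\zeta=\zeta^s$ and $\psi=\Phi/\nu_k-c_k^s$. For real $P\in C_c^\infty(\mathbb R^n)$, write $P(v)=\int\hat P(\xi)e^{i\xi\cdot v}d\xi$. Define
$$W_k[P]=\int\hat P(\xi)e^{i\xi\cdot\psi}\,d\xi,\qquad M^k_{il}[P]=\nu_k^{-1}\langle W_k[P]\,\mathcal F_{il}\rangle.$$
The matrix $W_k[P]$ is a bounded Lipschitz function of $\psi$. On commuting tuples it is the usual functional calculus.

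By Lemma 3.2, $(\varepsilon_kf_k)^{1/2}/\nu_k\to0$ in $L^2$. So Lemma 3.3 gives
$$\operatorname{tr}W_k[P]\to\sum_aP(\zeta_a),\qquad|W_k[P]|\to\Big(\sum_aP(\zeta_a)^2\Big)^{1/2}.$$
Here the suprema of the errors over the fibres tend to zero in $L^2(B)$.

Take a countable $\mathbb Q$-vector space of test functions $P$ that is $C^1$-dense and closed under differentiation. Along a subsequence, $f_k/\nu_k\rightharpoonup\bar f$ and $M^k[P]\rightharpoonup M[P]$ in $L^2$ for all such $P$. Then a.e.
$$|M[P]|\le C\bar f\,\Big(\sum_aP(\zeta_a)^2\Big)^{1/2}.$$
Hence for a.e. $x$ there are matrices $M_a$, equal whenever the corresponding values $\zeta_a$ are equal, such that $M[P]=\sum_aP(\zeta_a)M_a$.

By cyclicity of the trace and (4.2),
$$\partial_i\langle W_k[P]\rangle=\sum_l\langle W_k[\partial_lP]\nabla_i\psi_l\rangle=\sum_lM^k_{il}[\partial_lP]+O(\varepsilon_kf_k^2/\nu_k^2).$$
The error tends to zero in $L^1$. Therefore
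$$\partial_i\sum_aP(\zeta_a)=\sum_{a,l}\partial_lP(\zeta_a)(M_a)_{il}.$$
Comparing with the chain rule gives $M_a=D\zeta_a$ a.e. Any given $P$ can be included in the countable space, so we have shown
$$M^k_{il}[P]\rightharpoonup\sum_aP(\zeta_a)\,\partial_i\zeta_{a,l}.\tag{5.1}$$

Finally, $|F^+|\le1$ implies that $\mathcal F_{il}-\mathcal F_{li}$ and $g^{il}\mathcal F_{il}$ are bounded by $o(1)f_k+C\varepsilon_k$. After division by $\nu_k$ they tend to zero in $L^2$. Now (5.1) gives (1.1). ∎

**Lemma 5.2 (decay).** Let $\alpha=\alpha_0/8$. There are $\delta,\eta,\tau\in(0,1)$ and $K$ such that every configuration with the branch condition on $B_1$ and $K\varepsilon\le\sigma\le\eta$ satisfies
$$\sigma(0,\tau)\le\tau^\alpha\sigma.$$

*Proof.* Consider any sequence with the branch condition along which $\delta_k$, $\sigma_k$ and $\varepsilon_k/\sigma_k$ tend to zero. Apply (F4) to $u_{A_k}/\sigma_k$. By Lemmas 5.1 and 2.1, the limits $\zeta^s$ locally minimise Dir. Their energies are bounded by a universal constant. So (F2) gives $\mathcal G(\zeta^s(x),\zeta^s(0))\le C|x|^{\alpha_0}$ on $B_{1/4}$.

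Take $V_j=\{\sigma_k\,\gamma_j\cdot(c_k^s+\zeta_a^s(0))\}_{s,a}$. For fixed $r\le1/4$, Lemma 3.3 gives
$$\limsup_k\ \sigma_k^{-2}\operatorname{avg}_{B_r}D^2\le Cr^{2\alpha_0}.$$
By Lemma 3.1, $\sigma_k(0,r)\le C\sigma_k$ for large $k$. Apply Corollary 4.2 on $B_r$ with $\vartheta=r^{\alpha_0/2}$. This yields
$$\limsup_k\ \sigma_k(0,\rho_0r)^2/\sigma_k^2\le Cr^{\alpha_0/2}.$$
Here $C$ depends neither on $r$ nor on the sequence. Fix $r$ so small that the right side is less than $(\rho_0r)^{2\alpha}$, and put $\tau=\rho_0r$. The lemma follows by contradiction. ∎

**Theorem 5.3.** There are $\delta,\eta>0$ such that every configuration of size $\sigma\le\eta$ satisfies the following over $B_{3/4}$:

(a) $\rho^{2-n}\int_{B_\rho(x)}f^2\le C\sigma^2\rho^{2\alpha}$ for $0<\rho\le1/8$;

(b) $\varepsilon f\le C\sigma^2(\varepsilon/\sigma)^\alpha$;

(c) $\operatorname{dist}(h(p),h(p'))\le C\sigma\,(|\pi p-\pi p'|+\varepsilon)^\alpha$.

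In particular, the branch condition holds on $B_{3/4}$.

*Proof.* *Step 1: assume the branch condition on $B_1$.* Fix $x\in B_{3/4}$. Apply Lemma 5.2 at the radii $\tau^q/4$, $q=0,1,\dots$, until the first radius $r$ with $\sigma(x,r)<K\varepsilon/r$. Such a radius exists, because the sizes decrease while $\varepsilon/r$ grows. At each radius $r'$ visited, including $r$, we have $\sigma(x,r')\le C\sigma r'^\alpha$.

The first estimate of Lemma 3.2 now gives (a) for $\rho\ge r/2$. On $B_{r/2}(x)$, the second estimate gives
$$f\le C\sigma(x,r)^2/\varepsilon\le C\sigma(x,r)/r.$$
This implies (a) for $\rho\le r/2$. It also implies (b), because
$$\sigma(x,r)\le C\min(\sigma r^\alpha,\varepsilon/r)\le C\sigma(\varepsilon/\sigma)^{\alpha/(1+\alpha)}.$$
The metric derivative of $h$ is at most $Cf$. So (c) follows from (a) and Morrey's lemma along the base, and from (b) along the fibres.

*Step 2: remove the assumption.* Put $d(x)=7/8-|x|$. Let $(*_t)$ be the statement that $h$ has diameter at most $1/Q$ over $B_{td(x)}(x)$ for every $x\in B_{7/8}$.

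By Lemma 3.2, $h$ has diameter at most $C\sigma$ over any ball in $B_{7/8}$ of radius at most $\varepsilon/\sigma$. Thus $(*_t)$ holds for $t\le\varepsilon$.

Suppose $(*_t)$ holds with $t\le1/16$, and let $r=td(x)$. If $r>\varepsilon/\sigma$, then $\sigma(x,r)\le C\sigma$ by Lemma 3.1, and Step 1 applies to $B_r(x)$. So in all cases $h$ has diameter at most $C\sigma$ over $B_{r/2}(x)$. Any two points of $B_{2td(x)}(x)$ are joined by a chain of boundedly many such balls. For small $\eta$ this proves $(*_{2t})$.

Hence $(*_{1/8})$ holds. Apply Step 1 on the balls $B_{1/64}(x)$ for $x\in B_{3/4}$. Lemma 3.2 covers the remaining radii in (a). ∎

## 6. Proof of Theorem A, parts 1–3

The energy bound implies that $\lambda_k$ is bounded. Pass to a subsequence with $\lambda_k\to\lambda$ and $e_k\,d{\rm vol}_g\rightharpoonup\mu$. The remaining assertions are local, up to a diagonal argument.

**Reduction to $\lambda_k=0$.** Over a ball, (H1) gives $\omega_k=d\varpi_k$. Add constant multiples of the $dy^l$ so that $\varepsilon_k^{-1}\oint_{\varepsilon_k\gamma_j}\varpi_k$ equals $\gamma_j\cdot\nabla\mathcal K$ at one point. The derivative of this function in a direction $v$ is the mean of $\omega_k(v,\gamma_j)$ over the circle. So it converges uniformly to $\gamma_j\cdot\nabla\mathcal K$.

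The connection $A_k+\frac{i\lambda_k}{n\varepsilon_k}\varpi_k$ has $F^+=0$. This change subtracts $\frac\lambda n\nabla\mathcal K$ from the limiting sheets. It subtracts $Q\lambda_k^2/n$ from $e_k$ and $f_k^2$, and correspondingly $Q\lambda^2/n$ from $\sum|Du_a|_g^2$. So we may assume $\lambda_k=0$ in all four parts.

Near any point $x_0$, make the same linear change in $x$ and $y$ so that $g(x_0)=I$. On small balls, the $A_k$ with $k$ large are then configurations of any prescribed order, with any prescribed $\delta$.

**The set $S$.** Lemma 3.1 passes to the limit. Hence the density
$$\Theta_\mu(x)=\lim_{r\to0}r^{2-n}\mu\{x':|x'-x|_{g(x)}<r\}$$
exists and is finite everywhere. If it is below a locally uniform positive threshold, then Theorem 5.3 applies on a ball about $x$ for all large $k$. In that case $\Theta_\mu=0$ near $x$, by (a).

So $S=\{\Theta_\mu>0\}$ is closed, and the density is locally bounded below on $S$. It follows that $\mathcal H^{n-2}|_S\le C\mu$ locally.

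Preiss's theorem [P] says that a Radon measure on Euclidean space whose $(n-2)$-density exists and is positive and finite almost everywhere is $(n-2)$-rectifiable. Embed $(\Omega,g)$ locally and isometrically in a Euclidean space. By the Besicovitch differentiation theorem, $\mu|_S$ has the same density as $\mu$ at $\mu$-a.e. point of $S$. Hence $S$ is rectifiable.

**Part 1.** The curvature estimate is Theorem 5.3(b). By (c), a subsequence of $h_k$ converges locally uniformly off $S$ to a $C^\alpha$ function of $x$ alone. The limiting tuples commute, since $\varepsilon_kf_k\to0$. Their joint spectra define $u$.

The rescaled restrictions to $T_{x_k}$ have curvature $O(\varepsilon_kf_k)$. By Uhlenbeck compactness [U], every subsequence has a further subsequence converging in $C^0$ modulo gauge to a flat connection. Its holonomy identifies it with $u(x)$.

**Part 2.** Near a point outside $S$, choose the branches of the logarithms independently of $k$. Then $u_{A_k}$ is bounded in $W^{1,2}$ and converges uniformly to a lift of $u$. Apply Lemma 5.1 with $\nu_k=1$ and a single cluster $c_k=0$. Then apply Lemma 2.1.

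**Part 3.** In (5.1), take $P(v)=\gamma_j\cdot v$ on a large ball. By Lemma 3.3, $W_k[P]-\varphi_j\to0$ uniformly. So (4.3) gives
$$b_k^{jj'}\to2\sum_a(\gamma_j\cdot u_a)\,d(\gamma_{j'}\cdot u_a)$$
as distributions. By (2.2),
$$\kappa_k^{jj'}\to2\sum_ad(\gamma_j\cdot u_a)\wedge d(\gamma_{j'}\cdot u_a).$$
The right side is the form $\kappa^{jj'}$ associated with the diagonal 2-form $-i\varepsilon^{-1}\operatorname{diag}(du_{a,l}\wedge dy^l)$. By (1.1), that 2-form is primitive of type $(1,1)$ for the semi-flat structure.

Replacing $\omega_k$ by $\omega_\infty$ in (3.1) changes the normalised energy on compact sets by $o(1)$. The resulting expression is linear in the $\kappa_k^{jj'}$, with fixed smooth coefficients. Pass to the limit and apply (3.1) to the diagonal 2-form. The result is $\sum|Du_a|_g^2$. ∎

## 7. The curvature bound

We use two operations: removing the trace, and splitting along a spectral gap.

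**Removing the trace.** Consider a configuration of small size. The form $\operatorname{tr}F$ has bounded Hodge Laplacian. The mean value inequality on the universal cover gives $\varepsilon|\operatorname{tr}F|\le C\sigma$ over $B_{3/4}$.

The periods of $\operatorname{tr}F$ on the coordinate 2-tori are small and lie in $2\pi i\mathbb Z$, so they vanish. Thus $\operatorname{tr}F=d\mathfrak b$ for an imaginary 1-form $\mathfrak b$. The connection $A^\circ=A-\mathfrak b/Q$ has trace-free curvature. It is a configuration of the same order and no larger size, and
$$f\le f^\circ+C\sigma\quad\text{on }B_{3/4}.\tag{7.1}$$

The next lemma is analogous to the asymptotic orthogonality of Simpson and Mochizuki for Higgs bundles [Mo].

**Lemma 7.1 (splitting).** Given $m'\ge2$, let $m\ge2m'+n+4$. Let $A_k$ be configurations of order $m$ with the branch condition on $B_1$. Suppose the spectrum of some $\varphi_j$ avoids an interval of length $d_k\le1$, independent of the point. Put $\ell_k=\varepsilon_k/d_k$, and assume
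$$\ell_k\to0,\qquad\ell_k^2\sup|F_k|\to0.$$
Let $\Pi_k$ be the spectral projection for the part above the interval. Then $\nabla\Pi_k\to0$ in $C^{m'+1}$ over $B_{1/2}$.

Consequently, over $B_{1/2}$, the direct sum of the induced connections on $\operatorname{im}\Pi_k$ and $\ker\Pi_k$ differs from $A_k$ by $o(1)$ in $C^{m'+1}$. For large $k$, both summands become configurations of order $m'$ after dilating $B_{1/2}$.

*Proof.* Drop the index $k$ and put $\beta=\nabla\Pi$. Interior estimates at scale $\ell$ for the Bochner equation give $|\nabla^qF|\le C\ell^{-2-q}$ for $q\le m-2$. Differentiating (3.2) gives $|\nabla^q\varphi_j|\le Cd\,\ell^{-q}$ for $1\le q\le m-1$. The resolvent formula for $\Pi$ then gives, over $B_{7/8}$,
$$|\nabla^q\beta|\le C\ell^{-1-q}\qquad(q\le m-2).\tag{7.2}$$

The projection $\Pi$ is parallel along the $\theta^j$-circles. On such a circle, consider endomorphisms that are off-diagonal with respect to $\Pi$. In the frame of Section 4, $\nabla_\theta=\partial_\theta-i[\varphi_j,\cdot\,]$ acts on them with eigenvalues $i(2\pi q-t)$. Here $q\in\mathbb Z$ and $d\le|t|\le2\pi-2/Q$. So every off-diagonal $X$ satisfies
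$$\|X\|_{L^2(\text{circle})}\le C\ell\,\|\nabla_{\gamma_j}X\|_{L^2(\text{circle})}.\tag{7.3}$$

The form $\beta$ is off-diagonal, and $\beta(\gamma_j)=0$. Hence $\nabla_{\gamma_j}(\beta(v))=(d_A\beta)(\gamma_j,v)$ for constant vectors $v$. Use $L^2$ norms normalised by the fibre volume. For any cutoff $\chi(x)$, (7.3) gives
$$\|\chi\beta\|\le C\ell\,\|\chi\,d_A\beta\|.$$

Since $d_A\beta=[F,\Pi]$, we have
$$d_A^*d_A\beta=[d_A^*F,\Pi]+O(|F||\beta|).$$
The first term on the right is off-diagonal and has $m-1$ bounded derivatives along the circles. By (7.3) its norm is $O(\ell^{m-1})$. Pairing the equation with $\chi^2\beta$ gives
$$\|\chi d_A\beta\|^2\le C\ell^{m-1}\|\chi\beta\|+o(\ell^{-2})\|\chi\beta\|^2+C\|\chi d_A\beta\|\,\big\||d\chi|\beta\big\|.$$
Therefore $\|\chi\beta\|\le C\ell^{m+1}+C\ell\,\||d\chi|\beta\|$. Start from (7.2) and iterate on nested balls. This gives $\|\beta\|\le C\ell^m$ over $B_{2/3}$.

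On each $\ell$-ball of the universal cover centred over $B_{1/2}$, the root mean square of $\beta$ is thus at most $C\ell^{m-n/2}$. Gagliardo–Nirenberg interpolation with (7.2) gives
$$\ell^{1+q}|\nabla^q\beta|\le C\ell^{(m+1-n/2)/2}\qquad(q\le m'+1).$$
By the choice of $m$, this implies $|\nabla^q\beta|\to0$.

The direct sum connection is $A+(2\Pi-1)\beta$. Its $F^+$ has derivatives of order at most $m'$ bounded by $1+o(1)$. Dilation brings these bounds below one. ∎

Let $\mathcal H^t_\infty(E)$ be the infimum of $\sum r_i^t$ over coverings of $E$ by balls of radii $r_i$.

**Proposition 7.2.** For each $Q$ there is an order $m(Q)$ with the following property. Let $n-2<t\le n-1$ and $p=(t-n+2)/2$. There are $\delta,\eta,C$, depending also on $t$, such that every configuration of order $m(Q)$ and size $\sigma\le\eta$ satisfies
$$\mathcal H^t_\infty\big(B_{1/2}\cap\{f>L\}\big)\le C(\sigma/L)^p\qquad\text{for all }L>0.$$

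*Proof.* The estimate is trivial for $L\le C\sigma$. By (7.1), we may therefore assume $\operatorname{tr}F=0$. This settles $Q=1$, with $m(1)=2$. We proceed by induction, with $m(Q)=2m(Q-1)+n+4$.

**Claim.** There are $\delta,\eta,C_*$ such that every trace-free configuration as above admits finitely many balls $B_{r_i}(x_i)\subset B_1$, with $r_i\le1/4$ and sizes $\sigma_i=\sigma(x_i,r_i)$, for which
$$\sigma_i\le\sigma,\qquad\sum_ir_i^{t-p}\sigma_i^p\le\tfrac12\sigma^p,\tag{7.4}$$
$$\mathcal H^t_\infty\Big(\{f>L\}\cap B_{1/2}\setminus\bigcup_iB_{r_i/2}(x_i)\Big)\le C_*(\sigma/L)^p\quad\text{for all }L>0.\tag{7.5}$$

Grant the claim. Apply it again in each of the balls, and continue. The sizes never increase, so the claim always applies. A ball of radius $r$ has size at least $\varepsilon/r$, so the process terminates. By scaling, a ball of radius $r$ and size $\sigma'$ contributes at most $C_*r^{t-p}(\sigma'/L)^p$. By (7.4), generation $q$ contributes at most $C_*2^{-q}(\sigma/L)^p$. Summing over $q$ proves the proposition.

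Suppose the claim fails. Take counterexamples with $\delta_k\to0$, $\sigma_k\to0$ and $C_*=k$. If $\varepsilon_k/\sigma_k$ is bounded below along a subsequence, then $f_k\le C\sigma_k$ by Lemma 3.2. The claim then holds with no balls. So $\varepsilon_k/\sigma_k\to0$.

Apply (F4) to $u_{A_k}/\sigma_k$ on $B_{3/4}$. As in Lemma 5.2, the limits $\zeta^s$ locally minimise Dir. By Theorem 5.3(a) and Morrey's lemma, the convergence (2.1) is locally uniform.

If there are several clusters, put $Z_0=\emptyset$. Otherwise let $Z_0$ be the closed set where the single limit $\zeta$ is a $Q$-fold point. In that case the mean of $\zeta$ is constant, because (4.2) with $W=1$ shows that $\langle\Phi\rangle$ is constant. The regular set of $\zeta$ is connected by (F2), and $Z_0$ meets it in a relatively open and closed subset. So there are two cases.

*Case 1: $\zeta$ is a constant $Q$-fold point.* For suitable one-point sets $V_j$ we have $D/\sigma_k\to0$ in $L^2$. Apply Corollary 4.2 on $B_{1/4}(x)$, and let first $k\to\infty$ and then $\vartheta\to0$. This gives $\sigma_k(x,\rho_0/4)/\sigma_k\to0$ for each $x\in\bar B_{1/2}$. Choose finitely many of these balls whose halves cover $\bar B_{1/2}$. They satisfy (7.4) and (7.5) for large $k$, a contradiction.

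*Case 2: $\dim Z_0\le n-2$.* Since $t-p>n-2$, we can cover $Z_0\cap\bar B_{1/2}$ by finitely many balls $B_{r_i/2}(x_i)$ centred on it, with $\sum r_i^{t-p}$ as small as we wish. Theorem 5.3(a) gives $\limsup_k\sigma_k(x_i,r_i)/\sigma_k\le Cr_i^\alpha$. So we can arrange (7.4) for large $k$.

Let $x\in\bar B_{1/2}$ be an uncovered point. For large $k$, the tuple $u_{A_k}(x)$ has diameter at least $c_x\sigma_k$. By Lemma 3.3 and Theorem 5.3(a),(b), there is a fixed ball about $x$ over which some $\varphi_j$ has a spectral gap of length $d_k=c'_x\sigma_k$, with spectrum on both sides.

We have $\varepsilon_k/d_k\to0$, and Theorem 5.3(b) gives $\varepsilon_kf_k/d_k^2\to0$ uniformly. So Lemma 7.1 applies. It produces two configurations of lower rank and of size at most $C_x\sigma_k$. Before dilation, their curvatures satisfy $f_k\le f_k'+f_k''+\varepsilon_k$.

By induction, the part of $\{f_k>L\}$ in a fixed neighbourhood of $x$ has content at most $C_x(\sigma_k/L)^p$. Finitely many such neighbourhoods cover the compact set of uncovered points. This gives (7.5) with a constant independent of $k$, again a contradiction. ∎

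### Proof of Theorem A, part 4

Fix $x_0\notin S\cup Z$. Work in a small ball about $x_0$ on which the $A_k$ are configurations of small size and sufficiently high order.

If $u(x_0)$ is not a $Q$-fold point, some $\varphi_j$ has a spectral gap of fixed length near $x_0$. Lemma 7.1 applies, by Theorem 5.3(b). Splitting changes the holonomies by $o(1)$. So the holonomies of each summand converge to the sheets on one side of the gap.

Repeat this at most $Q-1$ times, shrinking the ball each time. We obtain summands $A_{k,s}$ of order at least $m(Q)$ whose holonomies converge uniformly to scalars.

The holonomies of $A^\circ_{k,s}$ are uniformly within $o(1)$ of scalars. They have constant determinants, by (3.2). By connectedness they are uniformly within $o(1)$ of constant scalars. Thus $D\to0$ for suitable one-point sets $V_j$. Corollary 4.2 then shows that, on a smaller ball, the size of $A^\circ_{k,s}$ tends to zero.

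Let $B$ be a still smaller closed ball about $x_0$. By (7.1),
$$f_k\le C_B\Big(1+\sum_sf^\circ_{k,s}\Big)\quad\text{on }B.$$
For any $t\in(n-2,n-1]$, cover $B$ by the halves of finitely many balls so small that Proposition 7.2 applies after normalising coordinates. This gives $\mathcal H^t_\infty(B\cap\{f^\circ_{k,s}>1\})\to0$. Hence there is a constant $L_B$, independent of $t$, with
$$\mathcal H^t_\infty\big(B\cap\{f_k>L_B\}\big)\to0.$$

Cover $\Omega\setminus(S\cup Z)$ by countably many such balls $B^1,B^2,\dots$. Pass to a subsequence for which
$$N_k=\bigcup_{i\le k}\big(B^i\cap\{f_k>L_{B^i}\}\big)\quad\text{satisfies}\quad\mathcal H_\infty^{n-2+1/k}(N_k)<2^{-k}.$$
Then $\limsup_kN_k$ has zero $\mathcal H^t$ measure for every $t>n-2$. The set $N=S\cup Z\cup\limsup_kN_k$ has the required properties.

Finally, suppose $x_0\notin S$ and $u(x_0)$ has $Q$ distinct values. Near $x_0$ the sheets are then single-valued solutions of the elliptic system (1.1), so $x_0\notin Z$. All the summands have rank one, so $f^\circ_{k,s}=0$ and $f_k\le C_B$ on $B$. ∎

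## 8. Proof of Proposition B

Let $\Omega\subset\mathbb C$ be the unit disc, with coordinate $z$ and $g=I$. Let $q$ be a nonconstant polynomial with simple zeros and $|q|\le1$ on $\Omega$. Solve
$$\Delta v=\varepsilon^{-2}\big(e^{2v}-|q|^2e^{-2v}\big),\qquad v|_{\partial\Omega}=0.$$
A smooth solution exists between the subsolution $\varepsilon^{-2}(|z|^2-1)/4$ and the supersolution $0$.

Let $\mathfrak a$ be the Chern connection of the metric $\operatorname{diag}(e^v,e^{-v})$ on the trivial holomorphic bundle. In the associated unitary frame, define Hermitian $\Phi_1,\Phi_2$ by
$$\Psi=\Phi_1-i\Phi_2=\begin{pmatrix}0&e^v\\qe^{-v}&0\end{pmatrix}.$$
Then $\bar\partial_{\mathfrak a}\Psi=0$ and $i*F_{\mathfrak a}+\frac12\varepsilon^{-2}[\Psi,\Psi^*]=0$. These are Hitchin's equations. They say that
$$A=\mathfrak a-i\varepsilon^{-1}(\Phi_1dy^1+\Phi_2dy^2)$$
is Hermitian–Yang–Mills with $\lambda=0$. The Yang–Mills equation gives
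$$f^2=e=\sum_{i,l}|\nabla_i\Phi_l|^2+\tfrac12\varepsilon^{-2}|[\Psi,\Psi^*]|^2=\tfrac12\Delta|\Psi|^2.$$

By the maximum principle, $|\Psi|^2\le2$. Hence $e$ is bounded in $L^1_{\rm loc}$, uniformly in $q$ and $\varepsilon$. This gives (H2).

Fix $q$ and let $\varepsilon\to0$. Then
$$|\Psi|^4-4|q|^2=\tfrac12|[\Psi,\Psi^*]|^2\to0\quad\text{in }L^1_{\rm loc}.$$
Therefore $e\to\Delta|q|=|q'|^2/|q|$ as distributions. This limit is unbounded near each zero of $q$.

Take a dense sequence of distinct points $z_1,z_2,\dots$ in $\Omega$. Choose $q_k$ vanishing at $z_1,\dots,z_k$. Choose $\varepsilon_k<1/k$ so small that $f_k>k$ somewhere within distance $1/k$ of each of these points.

Along any subsequence, the set $\bigcup_k\{f_k>L\}$ is then open and dense for every integer $L$. By Baire's theorem, $f_k$ is unbounded on a dense $G_\delta$ set. This set is uncountable, so it is not $0$-rectifiable. ∎
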